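\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3.5cm,right=3.5cm,top=3cm,bottom=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\thick}{thick}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Triv}{Triv}
\DeclareMathOperator{\Stab}{Stab}
\newcommand{\Hb}{\Hom^{\bullet}}
\newcommand{\Db}{\mathrm{D}^{\mathrm b}}
\newcommand{\Tw}{\mathrm{Tw}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\sgr}{\underline{\mathrm{gr}}\,}
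\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\XX}{\mathbb X}
\newcommand{\Z}{\mathbb Z}
\newcommand{\sh}[1]{\langle #1\rangle}

\title{Tilting-connectedness in Euclidean and tubular type\\ and spherical objects on Kleinian singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $B$ be the trivial extension of an algebra $A$ which is derived equivalent to a tame hereditary algebra or to a tubular algebra. We show that every tilting complex over $B$ is obtained by spherical twists from a tilting complex over $A$. If $B$ has at least three simple modules, any two basic tilting complexes are linked by irreducible mutations. This applies to the skew Brauer graph algebras of type $\widetilde D$ and to the zigzag algebras of type $\widetilde E$. The same argument works in Calabi--Yau dimension two. For the minimal resolution of a Kleinian singularity of type $D$ or $E$, it classifies the spherical objects supported on the exceptional fibre and shows that the space of stability conditions is connected. In type $A$, these two statements are theorems of Ishii--Uehara and of Ishii--Ueda--Uehara.
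\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

Over a symmetric algebra, a tilting complex can be mutated at any of its direct summands, and the result is again tilting \cite{AI}. For Brauer graph algebras and skew Brauer graph algebras, Soto describes such mutations by generalized Kauer moves \cite{So}. Mutations account for all derived equivalences only when every tilting complex can be reached from the algebra itself. An algebra for which irreducible mutations suffice is called \emph{tilting-connected}. Representation-finite symmetric algebras have this property, and so do all tilting-discrete symmetric algebras \cite{Ai13}. The latter include the Brauer graph algebras with nonsingular Cartan matrix \cite{AAC} and the symmetric algebras of tubular type with nonsingular Cartan matrix \cite{AHMW}. On the other hand, the trivial extension of the Kronecker algebra is not tilting-connected, see \cite{Ai25}.

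The first algebras to which these finiteness arguments do not apply are the trivial extensions of tame hereditary and of tubular algebras. Their Cartan matrices are singular and they are not tilting-discrete. They are Brauer graph algebras in type $\widetilde A$ and skew Brauer graph algebras in type $\widetilde D$ (cf.\ Example \ref{ex:skew}). Our first main result determines all their tilting complexes.

\begin{thm*}[Theorems \ref{thm:tilting} and \ref{thm:connected}]
Let $A$ be derived equivalent to the path algebra of an extended Dynkin quiver or to a tubular algebra, and let $B$ be its trivial extension.
\begin{enumerate}
\item Every basic tilting complex over $B$ is the image of $X\otimes_AB$ under a composition of spherical twists and their inverses, for some tilting complex $X$ over $A$.
\item If $A$ has at least three simple modules, then $B$ is tilting-connected.
\end{enumerate}
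\end{thm*}

The first assertion is a converse to Rickard's theorem that tilting complexes over $A$ induce tilting complexes over $B$ \cite{Ri89}. The second one is sharp because of the Kronecker algebra.

The problem has a well-known counterpart in algebraic geometry. Let $\cC$ be the derived category of coherent sheaves supported on the exceptional fibre of the minimal resolution of a Kleinian singularity. Bridgeland described one connected component of its space of stability conditions \cite{Br}. In type $A$, Ishii and Uehara classified the spherical objects and the autoequivalences of $\cC$ \cite{IU}, and Ishii, Ueda and Uehara proved that there is no other component \cite{IUU}. In types $D$ and $E$, the analogous results are known for the subcategory attached to the finite Dynkin diagram \cite{BDL,HW}, and Shimpi classified the t-structures of $\cC$ that are one tilt away from the standard one \cite{Sh}. To our knowledge, the questions have remained open for $\cC$ itself. Our second main result settles them.

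\begin{thm*}[Theorem \ref{thm:kleinian}]
Let $\cC$ be associated with a Kleinian singularity of type $D$ or $E$. Let $S_i$ be the simple objects of its standard heart and $\Br$ the group generated by their spherical twists.
\begin{enumerate}
\item Every spherical object of $\cC$ lies in the $\Br$-orbit of some $S_i$.
\item The group of autoequivalences of $\cC$ is generated by $\Br$, the shift and the autoequivalences preserving the standard heart.
\item The space of stability conditions on $\cC$ is connected.
\end{enumerate}
\end{thm*}

Both results follow from one statement on graded complexes over $B$ (Theorem \ref{thm:straight}). Such a complex is glued from finitely many complexes over $A$, which we call its levels. If it has no endomorphisms of negative degree, there are no morphisms from its lowest level to its highest level, and one tries to reduce the distance between them by twisting. Licata and Queffelec use this filtration in Dynkin type \cite{LQ}, and reductions of the same kind, for the cohomological length or for the phase, underlie \cite{Ai13,BDL,HW}. In Euclidean type the reduction gets stuck when the two extreme levels generate non-exceptional objects of two different tubes. This obstruction parallels the failure of the lattice property for dual Euclidean Artin groups \cite{MS}. The new idea is to measure the distance between levels separately at each tube. Since distinct tubes are orthogonal, the vanishing of morphisms holds for these local extreme levels too, and within a single tube the reduction cannot get stuck.

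We do not address the faithfulness of the braid group actions, nor the tilting complexes of skew Brauer graph algebras outside the derived equivalence classes above.

\medskip
\noindent\textbf{Organisation of the paper.} Section \ref{sec:graded} concerns arbitrary trivial extensions: we introduce levels, compute how twists change them and lift rigid complexes to graded ones. In Section \ref{sec:straight} we prove the straightening theorem. We apply it to tilting complexes in Section \ref{sec:tilting} and to Kleinian singularities in Section \ref{sec:kleinian}.

\section*{Notations and conventions}
\addcontentsline{toc}{section}{Notations and conventions}

We work over an algebraically closed field $k$ and write $D=\Hom_k(-,k)$. Modules are right modules. We put $\Hb(X,Y)=\bigoplus_i\Hom(X,Y[i])$. For a subcategory $\cF$, we write $\cF^\perp$ for the objects $Y$ with $\Hb(\cF,Y)=0$ and ${}^\perp\cF$ for those with $\Hb(Y,\cF)=0$. Two subcategories are \emph{orthogonal} if $\Hb$ vanishes between them in both directions.

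An object $F$ is \emph{exceptional} if $\Hb(F,F)=k$. A sequence $(F_1,\dots,F_s)$ of such objects is exceptional if $\Hb(F_j,F_i)=0$ for $j>i$. A thick subcategory $\cF$ is called \emph{exceptional} if it is generated by an exceptional sequence. In this case every object $X$ fits into triangles
\[R_\cF X\to X\to F'\to\qquad\text{and}\qquad F''\to X\to L_\cF X\to\]
with $F',F''\in\cF$, $R_\cF X\in{}^\perp\cF$ and $L_\cF X\in\cF^\perp$. The functors $L_\cF:{}^\perp\cF\to\cF^\perp$ and $R_\cF:\cF^\perp\to{}^\perp\cF$ are inverse equivalences. For a single exceptional object $F$ we have
\[L_FX=\Cone(\Hb(F,X)\otimes F\to X),\qquad R_FX=\Cone(X\to D\Hb(X,F)\otimes F)[-1].\]

\section{Graded complexes over trivial extensions}\label{sec:graded}

In this section, $A$ is a connected finite dimensional algebra of finite global dimension. We put $\cA=\per(A)$ and denote its Serre functor by $\nu=-\otimes_ADA$.

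\subsection{Levels}

We grade the trivial extension $B=\Triv(A)=A\oplus DA$ by placing $A$ in degree $0$ and $DA$ in degree $1$. Let $\cD$ be the homotopy category of bounded complexes of finitely generated graded projective $B$-modules. The degree shift is given by $(M\sh r)_n=M_{n+r}$. Since $DB\simeq B\sh1$ as graded bimodules, $\sh1$ is a Serre functor of $\cD$. We identify $X\in\cA$ with $X\otimes_AB\in\cD$. For $X,Y\in\cA$ we then have
\begin{equation}\label{eq:hom}
\Hb_\cD(X,Y\sh r)=\begin{cases}\Hb_\cA(X,Y)&\text{if }r=0,\\ \Hb_\cA(X,\nu Y)\simeq D\Hb_\cA(Y,X)&\text{if }r=1,\\0&\text{otherwise.}\end{cases}
\end{equation}
In particular $\cA$ is a full subcategory of $\cD$.

Each graded projective $B$-module is a sum of modules $(P\otimes_AB)\sh j$ with $P$ projective over $A$. Hence an object $T$ of $\cD$ amounts to finitely many bounded complexes $T_j$ of projective $A$-modules together with chain maps $T_j\to\nu T_{j+1}[1]$. We have $T\otimes_BA=\bigoplus_jT_j\sh j$, so $T\mapsto T_j$ is a triangulated functor $\cD\to\cA$. Moreover, $T$ has a finite filtration by subcomplexes $T_{\geq j}$ with $T_{\geq j}/T_{\geq j+1}=T_j\sh j$.

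\begin{defn}
Let $T$ be a nonzero object of $\cD$.
\begin{itemize}
\item We call $T_j\in\cA$ the \emph{$j$-th level} of $T$.
\item Given a thick subcategory $\cN$ of $\cA$, we say that $T$ \emph{lies in $[a,b]$ modulo $\cN$} if $T_j\in\cN$ for all $j\notin[a,b]$. The \emph{width} of $T$ is the least value of $b-a$ such that $T$ lies in $[a,b]$ modulo $0$.
\item We say that $T$ is \emph{positive} if $\Hb(T,T\sh r)=0$ for all $r<0$.
\item We say that $T$ is \emph{connected} if it is not a sum $T'\oplus T''$ of nonzero objects with $\Hb(T',T''\sh r)=0$ for all $r\in\Z$.
\end{itemize}
\end{defn}

The objects of width $0$ are those of the subcategories $\cA\sh j$. Positivity is used only through the following lemma.

\begin{lem}\label{lem:vanishing}
Let $T$ be a positive object which lies in $[a,b]$ modulo $\cN$, with $a<b$. Let $Y\in\cA$ be orthogonal to $\cN$.
\begin{enumerate}
\item If $Y$ is a direct summand of $T_b$, then $\Hb(T_a,Y)=0$.
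\item If $Y$ is a direct summand of $T_a$, then $\Hb(Y,T_b)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq:hom}, the space $\Hb(T_j\sh j,Y\sh a)$ vanishes for $j\neq a-1,a$. For $j=a-1$ it is dual to $\Hb(Y,T_{a-1})$, which is zero since $T_{a-1}\in\cN$. Using the filtration of $T$, we deduce that taking the $a$-th level is a bijection
\[\Hb(T,Y\sh a)\overset{\sim}{\longrightarrow}\Hb(T_a,Y).\]
In the same way, since $T_{b+1}\in\cN$, taking the $b$-th level is a bijection
\[\Hb(Y\sh b,T)\overset{\sim}{\longrightarrow}\Hb(Y,T_b).\]
Therefore every composition $T_a\to Y[i]\to T_b[i']$ is the $a$-th level of a morphism
\[T\longrightarrow Y\sh a[i]\longrightarrow T\sh{a-b}[i'].\]
This morphism is zero because $T$ is positive. We obtain (1) by choosing the second map to be a split monomorphism, and (2) by choosing the first one to be a split epimorphism.
\end{proof}

\subsection{Twists}

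Let $F\in\cA$ be exceptional. By \eqref{eq:hom}, $F\otimes_AB$ is a $0$-spherical object over $B$. Its spherical twist \cite{ST,RZ} is graded, so it gives an autoequivalence of $\cD$ which commutes with $\sh1$, namely
\[\Tw_F(T)=\Cone\Big(\bigoplus_{r\in\Z}\Hb(F\sh r,T)\otimes F\sh r\longrightarrow T\Big).\]
From \eqref{eq:hom} we read off
\begin{equation}\label{eq:twist}
\Tw_F(F)=F\sh{-1}[1],\qquad \Tw_F(E)=L_FE\ \ (E\in{}^\perp F),\qquad \Tw_F^{-1}(E)=R_FE\ \ (E\in F^\perp).
\end{equation}
In particular, if $E\in{}^\perp F$ is exceptional, then
\begin{equation}\label{eq:conj}
\Tw_{L_FE}\simeq\Tw_F\Tw_E\Tw_F^{-1}.
\end{equation}

\begin{defn}
We denote by $\Br$ the group of autoequivalences of $\cD$ generated by the twists $\Tw_F$, where $F$ runs through the exceptional objects of $\cA$.
\end{defn}

This group preserves positivity and connectedness.

\begin{lem}\label{lem:gF}
For every exceptional subcategory $\cF$ of $\cA$ there is $g_\cF\in\Br$ such that $g_\cF(\cF)=\cF\sh{-1}$ and $g_\cF(E)\simeq L_\cF E$ for all $E\in{}^\perp\cF$.
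\end{lem}

\begin{proof}
We argue by induction on the length of an exceptional sequence $(F_1,\dots,F_s)$ generating $\cF$. Put $F=F_s$, $\cF'=\thick(F_1,\dots,F_{s-1})$ and $g_\cF=g_{\cF'}\Tw_F$. If $E\in{}^\perp\cF$, then $L_FE$ belongs to $\thick(E,F)\subset{}^\perp\cF'$. Hence $g_\cF(E)\simeq L_{\cF'}L_FE=L_\cF E$. Next, $\cF$ is generated by $R_F\cF'$ and $F$. By \eqref{eq:twist}, their images are $\cF'\sh{-1}$ and $(L_{\cF'}F)\sh{-1}[1]$, and these generate $\cF\sh{-1}$.
\end{proof}

\begin{prop}\label{prop:move}
Let $\cF$ be an exceptional subcategory of $\cA$ and $\cN$ a thick subcategory orthogonal to $\cF$. Let $T$ lie in $[a,b]$ modulo $\cN$, with $a<b$.
\begin{enumerate}
\item If $T_b\in\cF\oplus\cN$ and $T_a\in{}^\perp\cF$, then $g_\cF T$ lies in $[a,b-1]$ modulo $\cN$.
\item If $T_a\in\cF\oplus\cN$ and $T_b\in\cF^\perp$, then $g_\cF^{-1}T$ lies in $[a+1,b]$ modulo $\cN$.
\item For any thick subcategory $\cM\supset\cF$ and any $j$, we have $(g_\cF^{\pm1}T)_j\in\cM$ if and only if $T_j\in\cM$.
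\end{enumerate}
\end{prop}

\begin{proof}
Consider the triangles $E_j\to T_j\to F_j\to$ with $E_j\in{}^\perp\cF$ and $F_j\in\cF$. The object $T$ is an iterated extension of the $E_j\sh j$ and the $F_j\sh j$. By Lemma \ref{lem:gF}, $g_\cF$ sends these to objects of $\cA\sh j$ and of $\cF\sh{j-1}$ respectively. Thus $(g_\cF T)_j$ is an extension of $L_\cF E_j$ and of an object of $\cF$ which is zero when $F_{j+1}=0$. Since $L_\cF E_j$ and $T_j$ are isomorphic modulo $\cF$, this proves (3) for $g_\cF$.

Under the hypotheses of (1), let $j<a$ or $j\geq b$. Then $E_j\in\cN$, so that $L_\cF E_j=E_j$, and moreover $F_{j+1}=0$. Hence $(g_\cF T)_j\in\cN$.

For $g_\cF^{-1}$ we use the triangles $F'_j\to T_j\to E'_j\to$ with $F'_j\in\cF$ and $E'_j\in\cF^\perp$. Then $(g_\cF^{-1}T)_j$ is an extension of $R_\cF E'_j$ and of an object of $\cF$ which is zero when $F'_{j-1}=0$. This gives (2) and the rest of (3) in the same way.
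\end{proof}

\subsection{Forgetting the grading}

Let $N\in\{0,2\}$. We denote by $B_N$ the algebra $A\oplus DA$, viewed as a dg algebra with zero differential and with $DA$ in cohomological degree $N$. Thus $B_0=B$. We write $\per(B_N)$ for the triangulated category generated by the direct summands of $B_N$.

A \emph{pair} $(X,\varphi)$ consists of a bounded complex $X$ of finitely generated projective $A$-modules and a chain map $\varphi:X\to\nu X[1-N]$. We identify it with the dg module $X\otimes_AB_N$ whose differential is $d_X+\varphi$. Pairs are closed under shifts and cones. So $\per(B_N)$ is a full subcategory of the homotopy category of pairs. As $DA$ is a square-zero ideal, an isomorphism $X\to X'$ in $\cA$ which is compatible in $\cA$ with $\varphi$ and $\varphi'$ lifts to an isomorphism of pairs in this homotopy category.

For $T\in\cD$, the maps $T_j\to\nu T_{j+1}[1]$ turn $\bigoplus_jT_j[Nj]$ into a pair. This defines a triangulated functor $U=U_N:\cD\to\per(B_N)$. It satisfies $U(T\sh1)=U(T)[N]$ and
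\begin{equation}\label{eq:U}
\Hom(UT,UT'[n])=\bigoplus_{r\in\Z}\Hom_\cD(T,T'\sh r[n-Nr]).
\end{equation}
It follows that $U$ intertwines $\Tw_F$ with the spherical twist along the $N$-spherical object $UF$. We use the same letters for the elements of $\Br$ and for the corresponding autoequivalences of $\per(B_N)$.

The gradability of rigid objects is a well-known principle, see for instance \cite{Ro}. Here it has a short proof in any characteristic.

\begin{lem}\label{lem:lift}
If $M\in\per(B_N)$ satisfies $\Hom(M,M[1])=0$, then $M\simeq UT$ for some $T\in\cD$.
\end{lem}

\begin{proof}
Write $M=(X,\varphi)$ and $V=\Hom_\cA(X,\nu X[1-N])$. We may assume that $\varphi\neq0$ in $V$. The endomorphism complex of $M$ is an extension of that of $X$ by $\Hom_A(X,\nu X)[-N]$. This gives an exact sequence
\[\End_\cA(X)\longrightarrow V\longrightarrow\Hom(M,M[1])=0,\]
whose first map is $h\mapsto\nu(h)\varphi-\varphi h$ up to sign. This map is the differential of the orbit map of $\varphi$ under the algebraic group $\mathrm{Aut}_\cA(X)$, so the orbit is open in $V$. It therefore contains almost all multiples of $\varphi$. Hence the stabilizer of the line $k\varphi$ acts on this line through a surjective character, and so does one of its maximal tori.

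We thus find a cocharacter $t\mapsto\sum_mt^me_m$ of $\mathrm{Aut}_\cA(X)$ which multiplies $\varphi$ by $t^n$ for some $n>0$. Here the $e_m$ are orthogonal idempotents with sum $1$. Let $X^{(j)}$ be the direct summand of $X$ given by the $e_m$ with $\lfloor m/n\rfloor=j$. Then $\varphi$ maps $X^{(j)}$ to $\nu X^{(j+1)}[1-N]$. So the complexes $T_j=X^{(j)}[-Nj]$ form an object $T$ of $\cD$ with $UT\simeq M$.
\end{proof}

\section{Straightening in Euclidean and tubular type}\label{sec:straight}

From now on we assume that $\cA\simeq\Db(\coh\XX)$ for a weighted projective line $\XX$ of domestic or tubular type. By \cite{GL}, this means that $A$ is derived equivalent to the path algebra of an extended Dynkin quiver or to a tubular algebra.

\subsection{Weighted projective lines}

We use the following standard facts, for which we refer to \cite{GL,LM}.

The category $\coh\XX$ is hereditary, and the Serre functor of $\cA$ is $\tau[1]$ for an autoequivalence $\tau$ of $\coh\XX$. An indecomposable object of $\cA$ is a shift of a vector bundle or of a torsion sheaf. The torsion sheaves supported at a point $x$ form a tube, whose rank is the weight $p_x$ of $x$. An indecomposable sheaf in this tube is exceptional if and only if its length is less than $p_x$. We call it, as well as its shifts, \emph{long} otherwise. Let $\cU_x$ be the thick subcategory generated by the tube at $x$. The $\cU_x$ are pairwise orthogonal. We put
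\[\cT=\bigoplus_x\cU_x\qquad\text{and}\qquad\cN_x=\bigoplus_{y\neq x}\cU_y.\]

The hypothesis on the type of $\XX$ enters through the following property.
\begin{itemize}
\item[$(*)$] Every indecomposable object of $\cA$ which is not exceptional is sent to a long torsion sheaf by some autoequivalence of $\cA$.
\end{itemize}
Indeed, in domestic type all indecomposable vector bundles are exceptional. In tubular type, every indecomposable object is sent to a torsion sheaf by an autoequivalence \cite{LM}.

\begin{lem}\label{lem:long}
Let $W\in\cU_x$ be long.
\begin{enumerate}
\item If $X\in\cA$ satisfies $\Hb(X,W)=0$ or $\Hb(W,X)=0$, then $X\in\cT$.
\item If $W'\in\cU_x$ is long, then $\Hb(W',W)\neq0$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $W$ and $W'$ are sheaves. They are uniserial, and every simple sheaf at $x$ occurs among any $p_x$ consecutive composition factors.

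(1) Let $V$ be a nonzero vector bundle. The functor $\Hom(V,-)$ is exact on torsion sheaves and is nonzero on some simple sheaf at $x$. Hence $\Hom(V,W)\neq0$. Since $\tau W$ is long too, $\Ext^1(W,V)\simeq D\Hom(V,\tau W)\neq0$. So no shift of $V$ is a summand of $X$.

(2) The sheaf $W'$ has a quotient of length at most $p_x$ with the same socle as $W$. This quotient embeds into $W$.
\end{proof}

\begin{lem}\label{lem:exc}
A thick subcategory $\cM$ of $\cA$ whose indecomposable objects are all exceptional is an exceptional subcategory.
\end{lem}

\begin{proof}
The length of an exceptional sequence is bounded by the rank of $K_0(\cA)$. Let $\cF$ be generated by an exceptional sequence of maximal length in $\cM$. An indecomposable object of $\cM\cap\cF^\perp$ would extend this sequence. So $\cM\cap\cF^\perp=0$, and thus $\cM=\cF$.
\end{proof}

\begin{rem}\label{rem:gen}
Every exceptional object of $\cA$ belongs to a full exceptional sequence, and any two full exceptional sequences are related by mutations and shifts \cite{CB,Me}. By \eqref{eq:twist} and \eqref{eq:conj}, the group $\Br$ is therefore generated by the twists along any one full exceptional sequence. Moreover, every exceptional object is up to shift in the $\Br$-orbit of a term of that sequence.
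\end{rem}

\subsection{The straightening theorem}

We now prove the result on which the rest of the paper relies.

\begin{thm}\label{thm:straight}
Let $T\in\cD$ be positive and connected. Then there are $g\in\Br$ and $j\in\Z$ such that $gT\in\cA\sh j$.
\end{thm}

The main step is to remove the torsion levels at both ends of $T$. For $T\in\cD$, we denote by $I(T)$ the smallest interval containing all $j$ with $T_j\notin\cT$.

\begin{prop}\label{prop:local}
Let $T$ be a positive object with $I(T)\neq\varnothing$. Then there is $g\in\Br$ such that $(gT)_j=0$ for all $j\notin I(T)$.
\end{prop}

\begin{proof}
For a point $x$, let $I_x(T)$ be the smallest interval containing all $j$ with $T_j\notin\cN_x$. It contains $I(T)$, with equality for all but finitely many $x$. If equality holds for all $x$, then $T_j\in\bigcap_x\cN_x=0$ for $j\notin I(T)$ and we are done. So it suffices to prove the following claim.

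\smallskip
\emph{If $I_x(T)\neq I(T)$, there is an exceptional subcategory $\cF\subset\cU_x$ such that $I_x(g_\cF T)$ or $I_x(g_\cF^{-1}T)$ is strictly contained in $I_x(T)$.}
\smallskip

\noindent Indeed, $\cF$ is then contained in $\cT$ and in $\cN_y$ for $y\neq x$. By Proposition \ref{prop:move}(3), the intervals $I(T)$ and $I_y(T)$ for $y\neq x$ do not change. Thus finitely many such steps make all the intervals equal to $I(T)$.

Write $I_x(T)=[a,b]$. Then $T$ lies in $[a,b]$ modulo $\cN_x$. We have $a<b$, because $[a,b]$ strictly contains the nonempty interval $I(T)$.

Assume first that $b\notin I(T)$. Then $T_b\in\cT$, so $T_b=Y\oplus Y'$ with $Y\in\cU_x$ and $Y'\in\cN_x$. Since $Y$ is orthogonal to $\cN_x$, Lemma \ref{lem:vanishing} gives $\Hb(T_a,Y)=0$. There are two cases.
\begin{itemize}
\item Suppose that $\thick(Y)$ contains no long object. Then $\cF=\thick(Y)$ is exceptional by Lemma \ref{lem:exc}. By Proposition \ref{prop:move}(1), $g_\cF T$ lies in $[a,b-1]$ modulo $\cN_x$.
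\item Suppose that $\thick(Y)$ contains a long object $W$. Then $\Hb(T_a,W)=0$. By Lemma \ref{lem:long}(1), we can write $T_a=Z\oplus Z'$ with $Z\in\cU_x$ and $Z'\in\cN_x$. By Lemma \ref{lem:long}(2), $\cF=\thick(Z)$ contains no long object, so it is exceptional. Moreover $T_b=Y\oplus Y'$ belongs to $\cF^\perp$. By Proposition \ref{prop:move}(2), $g_\cF^{-1}T$ lies in $[a+1,b]$ modulo $\cN_x$.
\end{itemize}

Assume now that $a\notin I(T)$. Then $T_a=Z\oplus Z'$ as above, and Lemma \ref{lem:vanishing} gives $\Hb(Z,T_b)=0$. If $\thick(Z)$ contains no long object, we apply Proposition \ref{prop:move}(2) to it. Otherwise Lemma \ref{lem:long} shows that $T_b=Y\oplus Y'$ as above and that $\thick(Y)$ contains no long object. We then apply Proposition \ref{prop:move}(1) to $\thick(Y)$. This proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:straight}]
We may assume that $T$ has minimal width in its $\Br$-orbit. Let $a$ and $b$ be the smallest and the largest $j$ with $T_j\neq0$, and suppose that $a<b$. By Lemma \ref{lem:vanishing} with $\cN=0$, we have $\Hb(T_a,T_b)=0$.

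If $\thick(T_b)$ or $\thick(T_a)$ were exceptional, Proposition \ref{prop:move} with $\cN=0$ would reduce the width. By Lemma \ref{lem:exc}, there are thus indecomposable objects $W\in\thick(T_b)$ and $W'\in\thick(T_a)$ which are not exceptional.

The statement to be proved does not involve the identification $\cA\simeq\Db(\coh\XX)$. By $(*)$ we can choose it so that $W$ is long. Since $\Hb(T_a,W)=0$, Lemma \ref{lem:long} gives $T_a\in\cT$. Hence $W'$ is long too, and $\Hb(W',T_b)=0$ gives $T_b\in\cT$. Consequently $I(T)\subset[a+1,b-1]$. If $I(T)$ is nonempty, Proposition \ref{prop:local} reduces the width, which is a contradiction.

So all levels of $T$ are in $\cT$. Let $\cD_x$ be the thick subcategory of $\cD$ generated by the $\cU_x\sh r$ for $r\in\Z$. By \eqref{eq:hom} these subcategories are pairwise orthogonal. Hence $T$ is a direct sum of objects of the $\cD_x$. As $T$ is connected, it belongs to a single $\cD_x$. Then $W$ and $W'$ are long objects of the same $\cU_x$ with $\Hb(W',W)=0$, contrary to Lemma \ref{lem:long}(2). Therefore $a=b$.
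\end{proof}

\section{Tilting complexes}\label{sec:tilting}

In this section $N=0$, so that $U:\cD\to\per(B)$ forgets the grading. All tilting complexes are assumed to be basic. We fix an identification $\cA=\Db(\coh\XX)$. An indecomposable object $X$ lies in $(\coh\XX)[d]$ for a unique $d$, which we denote by $\deg X$. For indecomposable objects $X$ and $Y$, we have
\begin{equation}\label{eq:deg}
\Hom(X,Y)\neq0\ \Longrightarrow\ \deg X\leq\deg Y\leq\deg X+1.
\end{equation}
A \emph{tilting sheaf} is a tilting object of $\cA$ which lies in $\coh\XX$.

If $X$ is a tilting object of $\cA$, then $UX=X\otimes_AB$ is tilting with endomorphism algebra $\Triv(\End X)$ \cite{Ri89}. Conversely, if $UX$ is tilting then so is $X$, as one sees from \eqref{eq:U} and by applying $-\otimes_BA$.

\subsection{Classification of tilting complexes}

\begin{thm}\label{thm:tilting}
For every tilting complex $M$ over $B$, there are $g\in\Br$, an autoequivalence $\Psi$ of $\cA$ and a tilting sheaf $X_0$ such that $M\simeq g\,U(\Psi X_0)$.
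\end{thm}

To apply Theorem \ref{thm:straight} we need a positive lift of $M$. We find it in the stable category. The next proposition is close to the results of \cite{PX} on algebras stably equivalent to trivial extensions.

\begin{prop}\label{prop:positive}
Every tilting complex $M$ over $B$ is isomorphic to $UT$ for a positive connected object $T$ with the following property: if $A'=\End_\cD(T)$ has finite global dimension, then $A'$ is the endomorphism algebra of a tilting sheaf.
\end{prop}

\begin{proof}
By Lemma \ref{lem:lift}, each indecomposable summand of $M$ lifts to $\cD$. Let $T$ be the sum of these lifts, and consider the graded algebra
\[B'=\bigoplus_{r\in\Z}\Hom_\cD(T,T\sh r)\simeq\End(M).\]
This algebra is connected because $B$ is, so $T$ is connected.

The objects $T\sh r$ form a tilting subcategory of $\cD$. Hence the bounded derived categories of graded modules over $B'$ and over $B$ are equivalent \cite{Ke,Ro}, and so are the stable categories of graded modules \cite{Ri89}. Together with Happel's theorem \cite[II.4.9]{Ha}, this gives triangle equivalences
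\begin{equation}\label{eq:stable}
\sgr B'\simeq\sgr B\simeq\cA.
\end{equation}
They assign a degree to each graded simple $B'$-module.

Serre duality in $\cD$ gives $DB'\simeq B'\sh1$. So the projective cover of a graded simple module $S$ has socle $S\sh{-1}$, and the Serre functor of $\sgr B'$ is $\sh1[-1]$. Thus $\sh1$ corresponds to $\tau[2]$ under \eqref{eq:stable}, and $\deg S\sh1=\deg S+2$. After replacing each summand of $T$ by a suitable degree shift, we may assume that the simple $B'$-modules $S_1,\dots,S_n$ concentrated in degree $0$ satisfy $\deg S_i\in\{0,1\}$.

If $S$ and $S'$ are graded simple modules with $\Ext^1(S,S')\neq0$, then $\deg S'\leq\deg S$ by \eqref{eq:deg}. The projective cover $P_i$ of $S_i$ has simple top and simple socle. So each composition factor $S_j\sh{-r}$ of $P_i$ is reached from the top by a chain of nonzero $\Ext^1$-groups, and reaches the socle by such a chain. It follows that
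\[\deg S_i-2\leq\deg S_j-2r\leq\deg S_i,\]
which forces $r\in\{0,1\}$. Hence $B'$ is concentrated in degrees $0$ and $1$. Since $M$ is tilting, $T$ is positive. Moreover $B'\simeq\Triv(A')$ as graded algebras.

Assume that $A'$ has finite global dimension. Happel's theorem for $A'$ and \eqref{eq:stable} give an equivalence $\Db(A')\simeq\cA$ which sends each simple $A'$-module to an object of degree $0$ or $1$. Comparing the two t-structures, we see that every sheaf has its $A'$-cohomology in degrees $0$ and $1$. Let $P=V[d]$ be an indecomposable projective $A'$-module, where $V$ is a sheaf. Both $\Hom(P,V[d])$ and $\Hom(P,\tau V[d+1])$ are nonzero. So $d$ and $d+1$ belong to $\{0,1\}$, that is $d=0$. Thus $A'$ corresponds to a tilting sheaf.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tilting}]
Let $T$ be as in Proposition \ref{prop:positive}. By Theorem \ref{thm:straight}, $T\simeq g(X\sh j)$ with $g\in\Br$ and $X\in\cA$. Then $M\simeq g\,UX$, so $X$ is a tilting object. Its endomorphism algebra $A'$ is derived equivalent to $A$, hence of finite global dimension. Thus $A'\simeq\End(X_0)$ for a tilting sheaf $X_0$. There are two equivalences $\Db(A')\to\cA$ sending $A'$ to $X_0$ and to $X$ respectively. Composing the second with the inverse of the first gives $\Psi$.
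\end{proof}

\subsection{Compatibility with tilting mutations}

The \emph{mutation class} of a tilting complex over $B$ is the set of tilting complexes obtained from it by sequences of irreducible left and right mutations in the sense of \cite{AI}. Autoequivalences of $\per(B)$ permute the mutation classes.

\begin{thm}\label{thm:connected}
If $A$ has at least three simple modules, then all tilting complexes over $B$ form a single mutation class.
\end{thm}

We use the notation of \cite{GL}. The line bundles are the $\cO(\vec y)$, where $\vec y$ runs through the group generated by elements $\vec x_i$ with $p_i\vec x_i=\vec c$. The canonical tilting sheaf $X_{\rm can}$ is the sum of $\cO$, $\cO(\vec c)$ and the $\cO(l\vec x_i)$ with $0<l<p_i$. Let $\cK$ be the mutation class of $UX_{\rm can}$.

We rely on the connectedness of the tilting graph of $\coh\XX$ \cite{BKL,FG}. It states that any two tilting sheaves are joined by a chain of tilting sheaves in which two consecutive terms have the form $X_1\oplus X'$ and $X_2\oplus X'$, with $X_1$ and $X_2$ indecomposable and related by an exchange sequence
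\begin{equation}\label{eq:exchange}
0\to X_1\to X''\to X_2\to0,\qquad X''\in\mathrm{add}(X').
\end{equation}

\begin{lem}\label{lem:class}
\begin{enumerate}
\item Let $\Psi$ be an autoequivalence or a duality of $\cA$. The complexes $U(\Psi X)$, where $X$ is a tilting sheaf, all lie in one mutation class.
\item Let $V$ be a vector bundle and $Z$ a torsion sheaf. If $V\oplus Z$ or $V\oplus Z[-1]$ is a tilting object, then its image under $U$ belongs to $\cK$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Applying $U\Psi$ to \eqref{eq:exchange} gives a triangle $M_1\to M''\to M_2\to$. Here $M_1$ and $M_2$ are indecomposable, $M''\in\mathrm{add}(M')$, and both $M_1\oplus M'$ and $M_2\oplus M'$ are tilting. Since $\Hom(M_2,M'[1])=0$, the first map is a left $\mathrm{add}(M')$-approximation. It is minimal because its cone has no summand in $\mathrm{add}(M')$. So the two tilting complexes are related by an irreducible mutation.

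(2) For $V\oplus Z$ we apply (1) to the identity. For $V\oplus Z[-1]$ we apply (1) to the derived duality with values in $\cO$. This duality preserves vector bundles and exchanges torsion sheaves with their shifts by $[-1]$. So $V\oplus Z[-1]$ and $X_{\rm can}$ are both duals of tilting sheaves.
\end{proof}

\begin{lem}\label{lem:shift}
We have $\Tw_{\cO(\vec y)}\cK=\cK[1]$ for every $\vec y$. If $p_1\geq2$, then $\cK[1]=\cK$.
\end{lem}

\begin{proof}
Put $F=\cO(\vec y)$. The other summands of the tilting sheaf $X_{\rm can}(\vec y)$ belong to ${}^\perp F$. For $0<l<p_i$, the object $L_F\cO(\vec y+l\vec x_i)$ is the cokernel of an injection of line bundles, hence a torsion sheaf. The exact sequence
\[0\to\cO(\vec y-\vec c)\to F^2\to\cO(\vec y+\vec c)\to0\]
gives $L_F\cO(\vec y+\vec c)=\cO(\vec y-\vec c)[1]$. By \eqref{eq:twist} we obtain
\[\Tw_F\,UX_{\rm can}(\vec y)\simeq U\big(F\oplus\cO(\vec y-\vec c)\oplus Z[-1]\big)[1]\]
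for a torsion sheaf $Z$. By Lemma \ref{lem:class}(2), this proves the first assertion.

Now let $p_1\geq2$, and let $S=L_{\cO(\vec x_1)}\cO(2\vec x_1)$ be the cokernel of $\cO(\vec x_1)\to\cO(2\vec x_1)$. It is an exceptional simple sheaf. The first assertion and \eqref{eq:conj} give $\Tw_S\cK=\cK[1]$.

We compute $\Tw_S\cK$ in a second way. The simple sheaf $\tau S$ is a quotient of $\cO(\vec x_1)$ and of no other summand of $X_{\rm can}$. Let $V$ be the sum of these other summands. By Serre duality $V\in S^\perp$, and so $S\oplus V$ is a tilting sheaf. For each summand $\cO(\vec y)$ of $V$, the space $\Hb(\cO(\vec y),S)$ is concentrated in degree $0$ and has dimension at most $1$. Hence $R_S\cO(\vec y)$ is a line bundle. By \eqref{eq:twist},
\[\Tw_S^{-1}\,U(S\oplus V)\simeq U(S[-1]\oplus R_SV).\]
By Lemma \ref{lem:class}(2), both $U(S\oplus V)$ and the right-hand side belong to $\cK$. Therefore $\Tw_S\cK=\cK$, and thus $\cK[1]=\cK$.
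\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:connected}]
The rank of $K_0(\cA)$ is $2+\sum_i(p_i-1)$, so we may assume that $p_1\geq2$. By Lemma \ref{lem:shift} and Remark \ref{rem:gen}, the class $\cK$ is stable under the shift and under $\Br$. By Theorem \ref{thm:tilting} and Lemma \ref{lem:class}(1), it remains to find, for each autoequivalence $\Psi$ of $\cA$, one tilting sheaf $X$ with $U(\Psi X)\in\cK$.

Each summand of $X_{\rm can}(n\vec c)$ receives a nonzero map from $\cO(n\vec c)$ and has a nonzero map to $\cO((n+1)\vec c)$. Moreover, every line bundle has a nonzero map to the simple sheaf at a fixed point of weight $1$. By \eqref{eq:deg}, the sequence $\deg\Psi\cO(n\vec c)$ is therefore nondecreasing and bounded above. For large $n$ it is constant, say equal to $m$. Then $\Psi X_{\rm can}(n\vec c)$ is the shift by $[m]$ of a tilting sheaf, and its image under $U$ belongs to $\cK[m]=\cK$.
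\end{proof}

\begin{ex}\label{ex:skew}
Assume that $\mathrm{char}\,k\neq2$. Consider the skew Brauer graph of multiplicity one
\[\times\ \text{---}\ \circ\ \text{---}\ \circ\ \text{---}\ \cdots\ \text{---}\ \circ\ \text{---}\ \times\]
with $s\geq2$ vertices $\circ$ and two degenerate edges. Its quiver is the double of $\widetilde D_{s+2}$. An admissible cut whose direction alternates along the line leaves an orientation $Q$ of $\widetilde D_{s+2}$ without paths of length two. By \cite{So}, the skew Brauer graph algebra is $\Triv(kQ)$. So it is tilting-connected, and the same holds for every skew Brauer graph algebra obtained from it by generalized Kauer moves. These moves treat the two summands attached to a degenerate edge simultaneously. Theorem \ref{thm:connected} says that all tilting complexes are reached once one may also mutate at these summands separately.
\end{ex}

\section{Zigzag algebras and Kleinian singularities}\label{sec:kleinian}

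Let $\Delta$ be an extended Dynkin diagram of type $\widetilde D$ or $\widetilde E$, and let $Q$ be an orientation of $\Delta$ without paths of length two. Let $F_i$, for $i\in\Delta$, be the simple $kQ$-modules. Put $\varepsilon_i=1$ if $F_i$ is projective and $\varepsilon_i=0$ otherwise. The objects $P_i=F_i[\varepsilon_i]$ form a tilting object of $\Db(kQ)$. We take $A$ to be its endomorphism algebra, which is again the path algebra of such an orientation, and we identify $\cA$ with $\Db(kQ)$. Then $B$ is the zigzag algebra of $\Delta$ \cite{HK}.

\subsection{Configurations of spherical objects}

\begin{prop}\label{prop:config}
Let $N\in\{0,2\}$. Let $(M_i)_{i\in\Delta}$ be objects of $\per(B_N)$ such that $\Hb(M_i,M_j)$ and $\Hb(UP_i,UP_j)$ are isomorphic as graded vector spaces for all $i,j$. Then there are $g\in\Br$ and an autoequivalence $\Psi$ of $\cA$ such that $M_i\simeq g\,U(\Psi P_i)$ for all $i$.
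\end{prop}

\begin{proof}
By Lemma \ref{lem:lift}, we have $M_i\simeq UT^i$ with $T^i\in\cD$. The space $\Hb(M_i,M_i)$ has dimension $2$. By \eqref{eq:U} and Serre duality, $\Hb(T^i,T^i\sh r)$ has dimension $1$ for $r=0,1$ and vanishes otherwise.

If $i\neq j$ and $\Hom_\cA(P_i,P_j)\neq0$, then $\Hb(T^i,T^j\sh r)$ is nonzero for exactly one $r$. Replacing $T^i$ by $T^i\sh s[-Ns]$ does not change $UT^i$. As $\Delta$ is a tree, we can thus arrange that $r=0$ for all such pairs. By Serre duality, $\Hb(T^j,T^i\sh r)$ is then nonzero only for $r=1$. So $T=\bigoplus_iT^i$ is positive and connected, and $\Hb_\cD(T^i,T^j)\simeq\Hb_\cA(P_i,P_j)$ as graded vector spaces for all $i,j$.

By Theorem \ref{thm:straight}, $T^i\simeq g(X_i\sh l)$ for some $g\in\Br$, $l\in\Z$ and $X_i\in\cA$. The $X_i$ can be ordered into an exceptional sequence whose length is the rank of $K_0(\cA)$. Such a sequence is full \cite{CB}. Hence $\bigoplus_iX_i$ is a tilting object. Its endomorphism algebra is isomorphic to $A$, since the quiver of $A$ has no paths of length two. We choose $\Psi$ with $\Psi P_i\simeq X_i[Nl]$.
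\end{proof}

\begin{cor}
The derived Picard group of the zigzag algebra $B$ is generated by the spherical twists along the indecomposable projective modules, the equivalences induced from the derived Picard group of $A$, and the Picard group of $B$.
\end{cor}

\begin{proof}
Let $\Phi$ be in the derived Picard group, and apply Proposition \ref{prop:config} with $N=0$ to the objects $\Phi(UP_i)$. By \cite{Ri91}, there is a two-sided tilting complex over $A$ restricting to $\Psi A$, and it induces a standard autoequivalence $\Psi_B$ of $\per(B)$ with $\Psi_BB\simeq U(\Psi A)$. Then $\Psi_B^{-1}g^{-1}\Phi$ fixes $B$, so it comes from the Picard group. We conclude with Remark \ref{rem:gen}.
\end{proof}

\subsection{Kleinian singularities}

Let $k=\mathbb C$, and let $G\subset SL_2(\mathbb C)$ be the finite subgroup with McKay graph $\Delta$. Let $\cC$ be the full subcategory of the bounded derived category of coherent sheaves on the minimal resolution of $\mathbb C^2/G$ formed by the objects supported on the exceptional fibre. It is $2$-Calabi--Yau, and an object $M$ is \emph{spherical} if $\Hb(M,M)\simeq k\oplus k[-2]$.

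By the McKay correspondence \cite{KV}, $\cC$ has a bounded t-structure whose heart is the category of finite dimensional nilpotent modules over $\mathbb C[x,y]\rtimes G$. This is the \emph{standard heart}. Its simple objects $S_i$, for $i\in\Delta$, are spherical, and $\dim\Ext^1(S_i,S_j)$ is the number of edges between $i$ and $j$. So the Euler form $\chi$ is the Cartan form of $\Delta$. It is even and positive semidefinite, with radical $\Z\delta$.

The algebra $\mathbb C[x,y]\rtimes G$ is Koszul. Hence the dg endomorphism algebra of $\bigoplus_iS_i$ is formal, and its cohomology is the zigzag algebra graded by path length \cite{HK}. Replacing $S_i$ by $S_i[\varepsilon_i]$ turns it into $B_2$. By \cite{Ke}, we can therefore identify
\[\cC=\per(B_2),\qquad S_i=UF_i.\]
By Remark \ref{rem:gen}, $\Br$ acts on $\cC$ through the group generated by the twists along the $S_i$.

Let $\Stab(\cC)$ be the space of locally finite stability conditions on $\cC$. Those whose heart is the standard heart lie in one connected component $\Stab_0(\cC)$, and this component is preserved by $\Br$ \cite{Br}. It is also preserved by the action of $\mathbb C$, hence by the shift.

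\begin{thm}\label{thm:kleinian}
\begin{enumerate}
\item Every spherical object of $\cC$ is isomorphic to $gS_i$ for some $g\in\Br$ and $i\in\Delta$.
\item Every triangle autoequivalence of $\cC$ is the composition of an element of $\Br$, a shift and an autoequivalence preserving the standard heart.
\item We have $\Stab(\cC)=\Stab_0(\cC)$.
\end{enumerate}
\end{thm}

We first refine Proposition \ref{prop:config} for $N=2$.

\begin{prop}\label{prop:heart}
Let $(S'_i)_{i\in\Delta}$ be objects of $\cC$ with $\Hb(S'_i,S'_j)\simeq\Hb(S_i,S_j)$ as graded vector spaces for all $i,j$. Then there are $g\in\Br$ and $m\in\Z$ such that the $S'_i$ are the objects $gS_i[m]$ up to isomorphism and permutation.
\end{prop}

\begin{proof}
By Proposition \ref{prop:config} applied to the $S'_i[\varepsilon_i]$, we may assume that $S'_i=U(\Psi F_i)$ for an autoequivalence $\Psi$ of $\cA$.

Recall that the Auslander--Reiten quiver of $\Db(kQ)$ consists of tubes and of the shifts of one component $\Z Q$. Each section of such a component is a tilting object with hereditary endomorphism algebra, and so determines a heart in $\cA$. Two sections of the same component are related by a sequence of reflections \cite{Ha}. The object $\Psi(kQ)$ is a section of the component containing $kQ[m]$ for some $m$, and the simple objects of its heart are the $\Psi F_i$.

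It thus suffices to show that a reflection changes the image under $U$ of the set of simple objects by an element of $\Br$. The reflection at a simple projective object $F$ of a heart replaces $F$ by $F[1]$. It replaces each other simple object $E$, which lies in $F^\perp$, by the universal extension $R_FE$. By \eqref{eq:twist}, we have
\[\Tw_F^{-1}UE=U(R_FE)\qquad\text{and}\qquad\Tw_F^{-1}UF=U(F\sh1[-1])=U(F[1]).\]
So the new set is the image of the old one under $\Tw_F^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kleinian}]
(1) Let $M$ be spherical. By Lemma \ref{lem:lift}, $M\simeq UT$ for some $T\in\cD$. By \eqref{eq:U} and Serre duality, $\Hb(T,T\sh r)$ has dimension $1$ for $r=0,1$ and vanishes otherwise. So $T$ is positive and indecomposable. By Theorem \ref{thm:straight}, its $\Br$-orbit contains $F\sh j$ for some $F\in\cA$, and $F$ is exceptional. By Remark \ref{rem:gen}, $M$ is then in the $\Br$-orbit of a shift of some $S_i$. The shift can be removed because the twist along $S_i$ sends $S_i$ to $S_i[-1]$.

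(2) Let $\Phi$ be an autoequivalence, and apply Proposition \ref{prop:heart} to the $\Phi S_i$. Then $g^{-1}\Phi[-m]$ permutes the $S_i$, so it preserves the standard heart.

(3) Let $\sigma$ be a locally finite stability condition with central charge $Z$. A stable object $E$ satisfies $\End(E)=k$, so
\[0\leq\chi(E,E)=2-\dim\Ext^1(E,E)\leq2.\]
Hence its class is a multiple of $\delta$ or a real root. There are finitely many real roots modulo $\delta$. So the central charges of stable objects lie in a finite union $\Sigma$ of cosets of $\Z Z(\delta)$. The set $\Sigma$ is countable. Rotating $\sigma$, which does not change its component, we may assume that no nonzero element of $\Sigma$ is real. The imaginary parts of the elements of $\Sigma$ form a finite union of cosets of a cyclic subgroup of $\mathbb R$. Thus there is $\epsilon>0$ such that $\mathrm{Im}\,Z(E)\geq\epsilon$ for every stable object $E$ of the heart $\mathcal H$ of $\sigma$. The same bound then holds for every nonzero object of $\mathcal H$, so $\mathcal H$ has finite length.

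The simple objects $S'_i$ of $\mathcal H$ are stable, and their classes form a basis of $K_0(\cC)$. For $i\neq j$ we have $\chi(S'_i,S'_j)=-\dim\Ext^1(S'_i,S'_j)$. The category $\cC$ is indecomposable, so the graph defined by these extension groups is connected. In particular no $S'_i$ has its class in the radical of $\chi$, and all the $S'_i$ are spherical. Their Gram matrix is therefore an indecomposable symmetric generalized Cartan matrix which is positive semidefinite and singular. So it is the Cartan matrix of an extended Dynkin diagram. This diagram is $\Delta$, because it is determined by the root lattice $K_0(\cC)/\Z\delta$.

By Proposition \ref{prop:heart}, $\mathcal H$ is the image of the standard heart under $g[m]$ for some $g\in\Br$ and $m\in\Z$. Hence $\sigma\in\Stab_0(\cC)$.
\end{proof}

Together with \cite{IUU}, Theorem \ref{thm:kleinian} shows that the space of stability conditions is connected for every Kleinian singularity.

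\end{document}
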